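\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\vep}{\varepsilon}

\title{Complexity of billiards in arbitrary polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the orbit growth of the billiard in a polygon, with no assumption on its angles. The number of generalized diagonals of length at most $T$, the number of families of periodic orbits of length at most $T$, and the number of itineraries with at most $T$ bounces are all at most $\exp(C(\log T)^{3/2})$. This answers Katok's problem of finding an explicit subexponential bound. The same estimate holds for saddle connections on every closed flat surface with cone points.
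\end{abstract}

\maketitle

\section{Statements and results}

The billiard in a polygon has zero entropy, so its complexity has to be measured by finer quantities. Three of them are classical. One can count the generalized diagonals, which are the trajectories going from a corner to a corner. One can count the families of parallel periodic orbits. Finally, one can count the sequences of sides that a trajectory is able to visit. The first quantity controls the other two.

When all the angles are rational multiples of $\pi$, the number of generalized diagonals of length at most $T$ is $O(T^2)$, by a theorem of Masur \cite{Masur}. For an arbitrary polygon, Katok \cite{Katok} proved that this number grows subexponentially; see also \cite{GKT,GH}. These proofs give no rate. Katok included the growth problem in his list of the five most resistant problems in dynamics \cite{Katok5}. A polynomial bound is expected, but already the problem of finding some explicit subexponential bound has remained open (see \cite{Gutkin,Sch1}).

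Polynomial estimates are known for the trajectories starting in a fixed direction \cite{GT}, and for those starting at a typical point \cite{GR}. They do not apply to the full count. The closest earlier results known to us are due to Scheglov \cite{Sch1,Sch2}, who proved that for Lebesgue almost every triangle and every $\epsilon>0$ the number of generalized diagonals is $O(\exp(T^{\epsilon}))$. His argument needs a Diophantine property of the angles.

In this paper we obtain the bound $\exp(C(\log T)^{3/2})$ for every polygon. Thus we solve the problem of the explicit subexponential estimate, and we improve the known rate for typical triangles as well. We do not reach a polynomial bound.

The method comes from the proof by Rold\'an, Saghin and Yang \cite{RSY} that partially hyperbolic flows with two dimensional center and no fixed points are entropy expansive. They count orbits of a two dimensional local dynamics by looking first at a one dimensional transversal. There, because of the order, cut points accumulate additively. The remaining direction only undergoes a shear which is linear in time, and this is absorbed by taking the transversal mesh $n$ times finer for orbits of length $n$. For us the transversal is the circle of directions at a corner, and the shear is the linear divergence of two rays. The new difficulty is that a beam of rays splits whenever it meets a corner, so the count could become multiplicative. We prevent this by looking at each diagonal from the end where its beam is thinner.

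We now fix the terminology. A \emph{flat surface} is a closed, connected, oriented surface $S$ with a Euclidean metric with conical singularities, together with a finite nonempty set $V$ of \emph{vertices} which contains the singularities. The cone angles and the holonomy are arbitrary. A \emph{saddle connection} is an oriented geodesic segment which joins two vertices, possibly equal, and has no vertex in its interior. We always rescale the metric so that \emph{the shortest saddle connection has length one}. Let $N(T)$ be the number of saddle connections of length at most $T$.

Every flat surface can be cut along saddle connections into Euclidean triangles whose corners are the points of $V$ (see \cite{BS}). We fix such a triangulation. We denote by $T_0$ the length of its longest edge, and by
$$
m=2(\#V-\chi(S))
$$
the number of its triangles.

\begin{maintheorem}\label{thm:main}
For every flat surface there exists $B>0$ such that
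$$
N(T)\leq B\exp\left((6m+6)(\log T)^{3/2}\right)\quad\text{for all } T\geq 1.
$$
\end{maintheorem}

By a \emph{polygon} we mean a compact connected region of the plane bounded by finitely many disjoint simple closed polygonal lines. It need not be convex or simply connected. Gluing two copies of a polygon $P$ along the boundary gives a flat surface, whose geodesics project to the billiard trajectories of $P$. Two periodic trajectories belong to the same \emph{family} if one can be moved to the other through parallel periodic trajectories. An \emph{itinerary} of length $n$ is the sequence of sides hit in $n$ consecutive bounces of a trajectory which avoids the corners.

\begin{corollary}\label{c:billiards}
For every polygon there exists $C>0$ such that, for all $T\geq2$, each of the following numbers is at most $\exp(C(\log T)^{3/2})$:
\begin{enumerate}
\item the number of generalized diagonals of length at most $T$;
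\item the number of families containing a periodic trajectory of length at most $T$;
\item the number of itineraries of length at most $T$.
\end{enumerate}
\end{corollary}

The first half of our argument already gives a quasi-polynomial estimate. It is weaker than Theorem \ref{thm:main} for a fixed surface, but its constants depend neither on the angles nor on the topology.

\begin{maintheorem}\label{thm:uniform}
For every flat surface and every $T\geq T_0$ we have
$$
N(3T/2)\leq 2000\,T^2N(T).
$$
Consequently $N(T)\leq N(T_0)\,(2000\,T^2)^{1+\log_{3/2}(T/T_0)}$.
\end{maintheorem}

A recursion of this shape, in which one pays a polynomial factor each time the length is divided by a constant, also underlies Gusfield's bound $n^{O(\log n)}$ for parametric shortest paths \cite{Gusfield}.

To go beyond Theorem \ref{thm:uniform} we study how the saddle connections cut the circles of directions. The directions issuing from a vertex form an oriented circle, whose length is the cone angle. Let $\Sigma$ be the disjoint union of these circles, and let $d$ be the distance on each of them. For $\xi\in\Sigma$, let $L(\xi)\in[1,\infty]$ be the length of the ray in the direction $\xi$ up to the first vertex that it meets. We identify a saddle connection with its initial direction, so that
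$$
\Theta_T=\{\xi\in\Sigma: L(\xi)\leq T\}
$$
has $N(T)$ elements. A \emph{$T$-gap} is a connected component of $\Sigma\setminus\Theta_T$.

We have no lower bound on the length of a gap, since the surface may be extremely close to one with three aligned vertices. What we can bound is the number of different orders of magnitude. Let $s(T)$ be the number of integers $j$ such that some $T$-gap has length in $(2^{-j-1},2^{-j}]$. The next lemma takes the place of a Diophantine condition.

\begin{lemma}\label{l:scales}
For every flat surface there exists $C>0$ such that $s(T)\leq CT^{6m+1}$ for all $T\geq T_0$.
\end{lemma}

The partitions of the directions by generalized diagonals, and the description of unfolded diagonals by trigonometric polynomials, were already used by Scheglov \cite{Sch1,Sch2}. The proof of Lemma \ref{l:scales} combines this description with a simple version of a lemma of Goemans from combinatorial optimization (see \cite{Radzik}).

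Our results leave open the expected polynomial bound, even in the following weak form.

\begin{question}
Is $N(T)$ bounded by a polynomial in $T$ for the double of Lebesgue almost every triangle?
\end{question}

We use both the order on the circle and the commutativity of plane rotations, and neither is available in higher dimension.

\begin{question}
Does the number of itineraries of the billiard in a convex polyhedron admit a quasi-polynomial bound?
\end{question}

Section \ref{s:gap} contains the basic count inside one gap and the proof of Theorem \ref{thm:uniform}. Lemma \ref{l:scales} is proved in Section \ref{s:scales}. In Section \ref{s:main} we put the two together and obtain Theorem \ref{thm:main} and Corollary \ref{c:billiards}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Counting inside a gap}\label{s:gap}

We begin with a standard fact, which shows in particular that the sets $\Theta_T$ are finite.

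\begin{lemma}\label{l:cross}
There exists $K>0$ such that every saddle connection of length at most $T$ passes through at most $KT$ triangles, counted with multiplicity. In particular $N(T)<\infty$.
\end{lemma}

\begin{proof}
Let $\alpha_{\min}$ be the smallest angle of the triangles. Choose $\rho>0$ so that, for every $v\in V$, the ball $B(v,3\rho)$ is a Euclidean cone which meets the edges only in radial segments. Along a geodesic of this cone which misses the apex, the polar angle is monotone and varies by less than $\pi$. Such a geodesic crosses the edges at most $1+\pi/\alpha_{\min}$ times, and a radial geodesic does not cross them at all.

By compactness there is $0<\rho'\leq\rho$ such that a geodesic segment of length at most $\rho'$, starting outside the balls $B(v,2\rho)$, crosses the edges at most once. The first claim follows by cutting the saddle connection into pieces of length at most $\rho'$. A saddle connection which is not an edge is determined by the corner in which it starts and by the sequence of edges that it crosses, and this gives the second claim.
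\end{proof}

From now on $T\geq T_0\geq1$. Then $\Theta_T$ contains the directions of all the edges. Hence there are exactly $N(T)$ gaps, and each of them is an open arc contained in one corner of one triangle. In particular each gap has length less than $\pi$.

For $\xi\notin\Theta_T$ we write $g(\xi)$ for the length of the $T$-gap containing $\xi$. If $L(\xi)<\infty$, we write $\bar\xi$ for the same saddle connection traversed backwards. The map $\xi\mapsto\bar\xi$ is an involution which preserves $L$. For $t\in\R$, we denote by $\xi+t$ the direction obtained by turning $\xi$ counterclockwise through the angle $t$.

The next lemma is our form of the linear shear. It converts an angle at one end of a saddle connection into an angle at the other end.

\begin{lemma}\label{l:triangle}
Let $\xi$ be a saddle connection, $\vep\in\{-1,1\}$ and $0<\delta<\pi$. Suppose that $L(\xi+\vep t)\leq L(\xi)$ for some $t\in(0,\delta]$. Let $\gamma$ be the smallest such $t$, and let $\zeta=\xi+\vep\gamma$. Then there exists a saddle connection $\eta=\bar\xi-\vep\psi$, with $\psi>0$, such that
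\begin{equation}\label{eq:triangle}
L(\eta)\leq L(\xi)-L(\zeta)+L(\xi)\delta
\qquad\text{and}\qquad
\psi\, L(\eta)\leq\frac\pi2L(\xi)\delta .
\end{equation}
\end{lemma}

\begin{proof}
The number $\gamma$ exists because $\Theta_{L(\xi)}$ is finite. Let $\Delta\subset\C$ be the triangle with corners $0$, $L(\xi)$ and $L(\zeta)e^{i\vep\gamma}$. It lies in the closed disk of radius $L(\xi)$ around $0$. We map $\rho e^{i\vep t}\in\Delta$ to the point at distance $\rho$ on the ray $\xi+\vep t$.

For $0<t<\gamma$ we have $L(\xi+\vep t)>L(\xi)$. So the map is well defined, it sends only the three corners of $\Delta$ into $V$, and it is an orientation preserving local isometry away from the corners. Therefore the side of $\Delta$ opposite to $0$ is mapped onto a saddle connection $\eta=\bar\xi-\vep\psi$, where $\psi$ is the angle of $\Delta$ at the corner $L(\xi)$.

The first inequality in \eqref{eq:triangle} is the triangle inequality through the point $L(\zeta)\in\C$. Since $L(\zeta)\leq L(\xi)$, the angle $\psi$ is acute. The law of sines then gives
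$$
\frac2\pi\,\psi L(\eta)\leq L(\eta)\sin\psi=L(\zeta)\sin\gamma\leq L(\xi)\delta. \qedhere
$$
\end{proof}

Let $r>0$ and $0<\ell\leq T$, and consider a saddle connection $\xi$ with $T<L(\xi)\leq 3T/2$. We introduce two properties of the far end of $\xi$.
\begin{itemize}
\item For $\vep\in\{-1,1\}$, we call $\xi$ \emph{$(r,\vep)$-free} if $\bar\xi-\vep t\notin\Theta_T$ for all $0\leq t\leq r$.
\item We call $\xi$ \emph{$(r,\ell)$-anchored} if there exists $\eta\in\Theta_{2\ell}$, on the same circle as $\bar\xi$, with $d(\eta,\bar\xi)\leq rT$.
\end{itemize}
If $g(\bar\xi)>2r$, then $\xi$ is $(r,\vep)$-free for at least one sign $\vep$.

\begin{lemma}\label{l:two}
Let $0<r\leq\pi/2$, $0<\ell\leq T$ and $\vep\in\{-1,1\}$. Let $\xi_1,\xi_2$ be two distinct $(r,\vep)$-free saddle connections with lengths in $(T,3T/2]$. Suppose that $|L(\xi_1)-L(\xi_2)|\leq\ell$, and that $\xi_1$ and $\xi_2$ bound an arc which is contained in a $T$-gap and has length
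$$
\delta\leq\frac{r\ell}{10T}.
$$
Then at least one of them is $(r,\ell)$-anchored.
\end{lemma}

\begin{proof}
Label the two directions so that $\xi_2=\xi_1+\vep\delta$. We will apply Lemma \ref{l:triangle} along the given arc, starting from one of its ends $\xi\in\{\xi_1,\xi_2\}$. We have $L(\xi)\delta\leq\frac{3}{20}r\ell\leq\ell/4$. So \eqref{eq:triangle} becomes
\begin{equation}\label{eq:two}
L(\eta)\leq L(\xi)-L(\zeta)+\frac\ell4,\qquad \psi\,L(\eta)\leq 3T\delta\leq\frac{3}{10}\,r\ell .
\end{equation}
Since $L(\eta)\geq1$, it follows that $d(\eta,\bar\xi)\leq\psi\leq rT$. Thus it is enough to arrange that $L(\eta)\leq2\ell$.

Suppose first that $L(\xi_1+\vep t)\leq L(\xi_1)$ for some $t\in(0,\delta]$. We start from $\xi=\xi_1$, with the sign $\vep$. The direction $\zeta$ lies in a $T$-gap, so $L(\zeta)>T$ and $L(\eta)\leq T/2+\ell/4\leq T$. Hence $\eta=\bar\xi_1-\vep\psi$ belongs to $\Theta_T$. Because $\xi_1$ is $(r,\vep)$-free, we must have $\psi>r$. Now the second estimate in \eqref{eq:two} gives $L(\eta)<\ell$.

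In the remaining case $L(\xi_1+\vep t)>L(\xi_1)$ for all $t\in(0,\delta]$. In particular $L(\xi_1)<L(\xi_2)$, so we can start from $\xi=\xi_2$, with the sign $-\vep$. The direction $\zeta$ lies on the arc, so $L(\zeta)\geq L(\xi_1)\geq L(\xi_2)-\ell$. The first estimate in \eqref{eq:two} gives $L(\eta)\leq 2\ell$.
\end{proof}

We can now count as in \cite{RSY}, with one mesh along the rays and a finer mesh in the transversal variable.

\begin{proposition}\label{p:count}
Let $r>0$ and $\Lambda\geq1$, and let $I$ be an arc of length at most $\Lambda r$ contained in a $T$-gap. Let
$$
\cF=\{\xi\in I:\ T<L(\xi)\leq 3T/2,\ \ g(\bar\xi)>2r\}.
$$
\begin{enumerate}
\item For every $0<\ell\leq T$, at most $33\Lambda(T/\ell)^2$ elements of $\cF$ are not $(r,\ell)$-anchored.
\item $\#\cF\leq300\Lambda T^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\cF\neq\emptyset$, and then $r<\pi/2$. Divide $I$ into $\lceil10\Lambda T/\ell\rceil$ arcs of length at most $r\ell/(10T)$. Divide $(T,3T/2]$ into $\lceil T/(2\ell)\rceil$ intervals of length at most $\ell$. For each $\xi\in\cF$ choose a sign $\vep$ for which $\xi$ is $(r,\vep)$-free.

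Put two elements of $\cF$ in the same class if they lie in the same small arc, have their lengths in the same small interval, and have the same sign. By Lemma \ref{l:two}, each class contains at most one element which is not $(r,\ell)$-anchored. The number of classes is at most
$$
\frac{11\Lambda T}{\ell}\cdot\frac{3T}{2\ell}\cdot2=33\Lambda\left(\frac T\ell\right)^2,
$$
which proves (1). For (2) take $\ell=1/3$. Then $\Theta_{2\ell}$ is empty, so no saddle connection is anchored.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uniform}}

We select the saddle connections which start from the smaller of their two gaps:
$$
\cE=\{\xi\in\Sigma:\ T<L(\xi)\leq3T/2,\ \ g(\xi)\leq g(\bar\xi)\}.
$$
If $T<L(\xi)\leq3T/2$, then at least one of $\xi$ and $\bar\xi$ belongs to $\cE$. Therefore
\begin{equation}\label{eq:half}
N(3T/2)\leq N(T)+2\,\#\cE .
\end{equation}

Let $J$ be a $T$-gap, of length $|J|$. The set $\cE\cap J$ is contained in the set $\cF$ of Proposition \ref{p:count} for
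\begin{equation}\label{eq:choice}
I=J,\qquad r=|J|/3,\qquad \Lambda=3 .
\end{equation}
So $\#(\cE\cap J)\leq900\,T^2$. There are $N(T)$ gaps, and \eqref{eq:half} gives
$$
N(3T/2)\leq(1+1800\,T^2)N(T)\leq2000\,T^2N(T).
$$
For the second statement, let $j=\lceil\log_{3/2}(T/T_0)\rceil$. We apply this inequality at the lengths $(3/2)^iT_0$, $0\leq i<j$, which are all smaller than $T$, and we use that $T\leq(3/2)^jT_0$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The number of scales}\label{s:scales}

Integer combinations of a fixed list of real numbers can be arbitrarily small, even if the coefficients are bounded. However, their absolute values form few clusters on the logarithmic scale, whatever the list is.

\begin{lemma}\label{l:linear}
Let $R,H\geq1$ be integers and let $x\in\R^R$. The set
$$
Y=\{\,|\langle n,x\rangle| :\ n\in\Z^R,\ \|n\|_1\leq H\,\}\setminus\{0\}
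$$
can be covered by at most $R$ intervals of the form $[y/(RH^R),\,y]$, $y>0$.
\end{lemma}

\begin{proof}
The set $Y$ is finite. Let $y_0$ be its largest element and, for as long as possible, let $y_{i+1}$ be its largest element which is smaller than $y_i/(RH^R)$. It is enough to show that this process cannot produce $y_0,\dots,y_R$.

Suppose that it does, and write $y_i=\langle n_i,x\rangle$ with $\|n_i\|_1\leq H$. The $R+1$ vectors $n_i$ are linearly dependent. Cramer's rule, applied to a minimal dependent subfamily, gives a nontrivial relation $\sum a_in_i=0$. Up to sign, its nonzero coefficients are minors of order at most $R$ of the matrix with rows $n_i$. So the $a_i$ are integers, and $|a_i|\leq H^R$ by Hadamard's inequality.

We have $\sum a_iy_i=0$. Let $i$ be the first index with $a_i\neq0$. Then $i<R$, and
$$
y_i\leq|a_i|y_i\leq H^R\sum_{j>i}y_j\leq RH^Ry_{i+1}<y_i,
$$
which is absurd.
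\end{proof}

\subsection{Proof of Lemma \ref{l:scales}}

Let $\alpha\in\R^{3m}$ be the list of the angles of all the triangles. Let $M=\lceil KT\rceil$, with $K$ as in Lemma \ref{l:cross}.

Consider a $T$-gap of length $g\leq\pi/2$, with endpoints $\xi_1,\xi_2\in\Theta_T$. It lies in a corner of a triangle. Place a copy $\Delta_1$ of this triangle in $\C$, with that corner at $0$ and with one of its sides on the real axis. Unfold each of $\xi_1$ and $\xi_2$ starting from $\Delta_1$. They become segments $[0,z_1]$ and $[0,z_2]$ which form the angle $g$, and $1\leq|z_1|,|z_2|\leq T$. The number
$$
y=|\operatorname{Im}(\overline{z_1}z_2)|=|z_1||z_2|\sin g
$$
is positive and satisfies
\begin{equation}\label{eq:compare}
y/T^2\leq g\leq2y .
\end{equation}

Each of the two unfoldings is a chain of at most $M$ triangles $\Delta_1,\Delta_2,\dots$, in which consecutive triangles share a side. Modulo $\pi$, the directions of two sides of a triangle differ by plus or minus one of its angles. By induction on $q$, every side of $\Delta_q$ is a vector $\pm\lambda e^{i\langle k,\alpha\rangle}$, where $\lambda$ is the length of an edge of the triangulation, $k\in\Z^{3m}$ and $\|k\|_1\leq q$. Moreover, every corner of $\Delta_q$ is joined to $0$ by a path made of at most $q$ sides of the chain.

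Thus $z_1$ and $z_2$ are sums of at most $M$ such vectors. It follows that $\operatorname{Im}(\overline{z_1}z_2)$ is a sum of at most $M^2$ terms of the form
$$
\pm\lambda\lambda'\sin\langle k,\alpha\rangle,\qquad k\in\Z^{3m},\quad\|k\|_1\leq2M,
$$
where $\lambda$ and $\lambda'$ are lengths of edges. The numbers $\lambda\lambda'\sin\langle k,\alpha\rangle$ form a list which does not depend on the gap, and which has $R\leq(3m)^2(4M+1)^{3m}$ entries.

We apply Lemma \ref{l:linear} to this list, with $H=M^2$. By \eqref{eq:compare}, the gap lengths which do not exceed $\pi/2$ are covered by at most $R$ intervals, each having endpoints in the ratio $2T^2RH^R$. Such an interval meets at most $2+\log_2(2T^2RH^R)$ of the intervals $(2^{-j-1},2^{-j}]$. The lengths in $(\pi/2,\pi)$ account for at most two further values of $j$. We conclude that
$$
s(T)\leq2+R\left(3+2\log_2T+\log_2R+R\log_2H\right).
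$$
Since $R=O(T^{3m})$ and $H=O(T^2)$, the right hand side is $O(T^{6m+1})$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Growth of saddle connections and of billiard orbits}\label{s:main}

Let us explain the plan before giving the details. In Theorem \ref{thm:uniform} we paid a factor $T^2$ to shorten the saddle connections by one third. By Proposition \ref{p:count}, the price is only $(T/\ell)^2$ for those which are not anchored. An anchored saddle connection points almost along another one of length at most $2\ell$. Up to polynomially many choices, it is determined by this short saddle connection and by the scale of its gap, and there are only polynomially many scales. So we either shorten by one third at a small cost, or we shorten by the large factor $T/(2\ell)$ at a polynomial cost. The choice $T/\ell=e^{\sqrt{\log T}}$ balances the two alternatives.

\begin{proof}[Proof of Theorem \ref{thm:main}]
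Let $T\geq T_0$ and $0<\ell\leq T$, and let $\cE$ be the set in \eqref{eq:half}. Let $\cE_1$ be the set of those $\xi\in\cE$ which are $(g(\xi)/3,\ell)$-anchored, and let $\cE_0=\cE\setminus\cE_1$.

{\bf Saddle connections which are not anchored.} We apply part (1) of Proposition \ref{p:count} in each of the $N(T)$ gaps, with the choice \eqref{eq:choice}. This gives
\begin{equation}\label{eq:E0}
\#\cE_0\leq100\left(\frac T\ell\right)^2N(T).
\end{equation}

{\bf Anchored saddle connections.} To each $\xi\in\cE_1$ we assign a pair $(j,\eta)$ such that
$$
2^{-j-1}<g(\xi)\leq2^{-j},\qquad\eta\in\Theta_{2\ell},\qquad d(\eta,\bar\xi)\leq2^{-j}T .
$$
At most $s(T)N(2\ell)$ pairs occur. Fix one of them, and let $U$ be the closed ball of radius $2^{-j}T$ around $\eta$ in its circle.

If $\xi$ is assigned to $(j,\eta)$, then $\bar\xi\in U$ and $g(\bar\xi)\geq g(\xi)>2^{-j-1}$. So $\bar\xi$ lies in a component $I$ of $U\setminus\Theta_T$ which is contained in a gap longer than $2^{-j-1}$. The length of $U$ is at most $2^{1-j}T$, and all the components of $U\setminus\Theta_T$ except at most two are entire gaps. Hence there are at most $4T+2\leq6T$ possibilities for $I$.

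Now we count from the other end. Let $r=2^{-j-2}$ and $\Lambda=8T$. The arc $I$ is contained in a gap and has length at most $\Lambda r$. The reverse of $\bar\xi$ is $\xi$, and $g(\xi)>2r$. Therefore $\bar\xi$ belongs to the set $\cF$ of Proposition \ref{p:count} for these $I$, $r$ and $\Lambda$. By part (2) of that proposition, this set has at most $2400\,T^3$ elements. Altogether,
\begin{equation}\label{eq:E1}
\#\cE_1\leq14400\,T^4s(T)N(2\ell).
\end{equation}

{\bf The recursion.} Let $A=6m+6$. We combine \eqref{eq:half}, \eqref{eq:E0}, \eqref{eq:E1} and Lemma \ref{l:scales}. We obtain a constant $C_1$, depending only on the surface, such that
\begin{equation}\label{eq:recursion}
N(3T/2)\leq201\left(\frac T\ell\right)^2N(T)+C_1T^{A-1}N(2\ell)
\end{equation}
whenever $T\geq T_0$ and $0<\ell\leq T$.

Write $x=\log T$, take $\ell=Te^{-\sqrt x}$, and let $\Phi(t)=\exp(A(\log t)^{3/2})$ for $t\geq1$. Choose $T_1\geq T_0$ so large that, for all $T\geq T_1$, we have $1\leq2\ell\leq T$ and
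$$
(x-\sqrt x+\log2)^{3/2}\leq x^{3/2}-x,\qquad
201e^{2\sqrt x}+\frac{C_1}{T}\leq e^{\frac35A\sqrt x}.
$$
The first of these two inequalities says that $\Phi(2\ell)\leq T^{-A}\Phi(T)$. Also, by convexity, $(x+\log\frac32)^{3/2}\geq x^{3/2}+\frac35\sqrt x$, so that $\Phi(3T/2)\geq e^{\frac35A\sqrt x}\Phi(T)$.

Choose $B$ such that $N\leq B\Phi$ on $[1,3T_1/2]$. If $T\geq T_1$ and $N\leq B\Phi$ on $[1,T]$, then \eqref{eq:recursion} gives
$$
N(3T/2)\leq B\Phi(T)\left(201e^{2\sqrt x}+\frac{C_1}{T}\right)\leq B\Phi(3T/2).
$$
By induction on $j$, the bound $N\leq B\Phi$ holds on $[1,(3/2)^jT_1]$ for every $j\geq1$. This proves the theorem.
\end{proof}

\subsection{Proof of Corollary \ref{c:billiards}}

Let $S$ be the double of the polygon $P$, and let $V$ be the set of corners. Rescaling $P$ only changes the constant in the statement, so we may assume that $S$ is normalized. We bound each of the three quantities in terms of $N$. The corollary then follows from Theorem \ref{thm:main}.

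{\bf Generalized diagonals.} A generalized diagonal lifts to a saddle connection of the same length, and distinct diagonals have distinct lifts. So the first quantity is at most $N(T)$.

{\bf Periodic families.} A periodic trajectory of length at most $T$ lifts to a closed geodesic of $S\setminus V$ of length at most $2T$. This geodesic lies in a maximal flat cylinder of parallel closed geodesics, which projects into a single family. The boundary of the cylinder is made of saddle connections of length at most $2T$. A saddle connection has at most one such cylinder on its left. So the second quantity is at most $N(2T)$.

{\bf Itineraries.} The itinerary of a trajectory is the sequence of sides crossed by its lift to $S$. Let $n\geq2$, let $D$ be the diameter of $P$, and let $T'=\max\{T_0,nD\}$. For $\xi$ outside the finite set $\Theta_{T'}\cup(\Theta_{T'}+\pi)$, we define a word $W(\xi)$ as the concatenation of three pieces:
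\begin{itemize}
\item the first $n$ sides crossed by the ray $\xi-\pi$, in reverse order;
\item the sides leaving the vertex in the directions $\xi-\pi+t$, $0<t<\pi$, listed in the order of $t$;
\item the first $n$ sides crossed by the ray $\xi$.
\end{itemize}
Each of the two rays makes its first $n$ crossings within length $nD$, and the directions of the sides belong to $\Theta_{T'}$. Hence $W$ is locally constant, and it takes at most $2N(T')$ values. The length of $W(\xi)$ is at most $2n+K'$, where $K'$ depends only on the smallest angle of $P$.

We claim that every itinerary $w$ of length $n$ is a block of consecutive letters of some $W(\xi)$. Realize $w$ by a geodesic segment $\sigma\subset S\setminus V$, going from the first crossing to the last one. Nearby segments realize $w$ too. There are countably many saddle connections and the holonomy group is countable. So we may assume that no parallel transport in $S\setminus V$ makes $\sigma$ parallel to a saddle connection.

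Slide $\sigma$ to the left, parallel to itself, keeping its endpoints on their sides. The itinerary does not change until the segment meets a vertex. This eventually happens, because the first endpoint moves at constant speed along a side of finite length. The limit line leaves this vertex in some direction $\xi$, and it arrives along the ray $\xi-\pi$. By the choice of $\sigma$, neither ray meets a vertex again. Looking at the sides crossed just before the limit position, we see that $w$ is a block of $W(\xi)$, as claimed.

Therefore there are at most $2(n+K'+1)N(T')$ itineraries of length $n$. Summing over $n\leq T$ completes the proof. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
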